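\documentclass[oneside]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\CAT}{\mathrm{CAT}(0)}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Convex cocompact walls]{Convex cocompact walls and relatively geometric actions of lattices in $\SO(n,1)$}
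\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $n\geq 3$, every non-uniform arithmetic lattice in $\SO(n,1)$ acts relatively geometrically on a $\CAT$ cube complex with finite edge stabilizers. This completes the list of non-uniform arithmetic lattices which have relatively geometric actions. The main step is to find convex cocompact subgroups whose limit sets separate the sphere at infinity and lie arbitrarily close to a given round sphere. For $n\geq 5$ these lattices have no closed totally geodesic hypersurfaces to supply such subgroups. We prove the corresponding results for every cubulated group which is hyperbolic relative to virtually abelian subgroups of rank at least two.
\end{abstract}

\maketitle

\section{Introduction}

Sageev's construction \cite{Sageev} turns a collection of walls in a group into an action on a $\CAT$ cube complex. When the action is proper and cocompact, the group is said to be \emph{cubulated}. The surfaces of Kahn--Markovic \cite{KM} cubulate closed hyperbolic $3$--manifold groups \cite{BW}, and this is where Agol's proof of the Virtual Haken Conjecture \cite{Agol} begins. For a group $\Gamma$ which is hyperbolic relative to a collection $\cP$, Einstein--Groves \cite{EG20} introduced \emph{relatively geometric} actions. These are cocompact, each element of $\cP$ fixes a point, and every infinite cell stabilizer has finite index in a conjugate of an element of $\cP$.

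Non-uniform lattices in $\SO(3,1)$ have such actions because there are many walls which avoid the cusps. Closed quasi-Fuchsian surfaces in cusped hyperbolic $3$--manifolds were found by Masters--Zhang \cite{MZ} and Baker--Cooper \cite{BC}. Cooper--Futer \cite{CF} and Kahn--Wright \cite{KW} proved that they are ubiquitous, and Einstein--Groves used the surfaces of \cite{CF} to build the action.

In the other direction, Bregman--Groves--Zhu \cite{BGZ} showed that non-uniform lattices in $\PU(n,1)$, $n\geq 2$, have no relatively geometric actions. They deduced that the only semisimple groups whose non-uniform lattices can have one are the groups $\SO(n,1)$, and they recorded as open whether the $3$--dimensional results extend to larger $n$. A non-uniform arithmetic lattice does have many totally geodesic hypersurfaces, which Bergeron--Haglund--Wise \cite{BHW} used to build a proper action. These walls run out the cusps, however, and cut them. For $n\geq 5$ this happens for every one of them, since an indefinite rational quadratic form in at least five variables is isotropic. Our first result settles the question for all non-uniform arithmetic lattices.

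\begin{theorem}\label{thm:lattice}
Let $\Gamma\leq \SO(n,1)$ be a non-uniform arithmetic lattice with $n\geq 3$, and let $\cP$ be its collection of cusp subgroups. Then $(\Gamma,\cP)$ acts relatively geometrically on a $\CAT$ cube complex with finite edge stabilizers and convex cocompact hyperplane stabilizers.
\end{theorem}

\begin{corollary}\label{cor:classification}
Let $G$ be a connected simple Lie group of real rank one with trivial center, and let $\Gamma\leq G$ be a non-uniform arithmetic lattice. Then $\Gamma$ acts relatively geometrically on a $\CAT$ cube complex, with respect to its cusp subgroups, if and only if $G\cong\SO^+(n,1)$ for some $n\geq 2$.
\end{corollary}

\begin{proof}
Necessity is \cite[Corollary 1.2]{BGZ}. Sufficiency is Theorem \ref{thm:lattice} when $n\geq 3$. The case $n=2$, where $\Gamma$ is virtually free, is noted in the introduction of \cite{BGZ}.
\end{proof}

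The method applies well beyond lattices. Call a subgroup of a relatively hyperbolic group \emph{convex cocompact} if it is relatively quasi-convex and meets every conjugate of a peripheral subgroup in a finite group. For lattices in $\SO(n,1)$ this is the usual notion.

\begin{theorem}\label{thm:general}
Let $\Gamma$ be hyperbolic relative to a finite collection $\cP$ of virtually abelian subgroups of rank at least two. If $\Gamma$ is cubulated, then $(\Gamma,\cP)$ acts relatively geometrically on a $\CAT$ cube complex with finite edge stabilizers and convex cocompact hyperplane stabilizers.
\end{theorem}

The closest earlier result is due to Groves--Manning \cite{GM22}, who recubulate such groups to get a \emph{weakly} relatively geometric action. In that kind of action, hyperplane stabilizers may contain finite-index subgroups of peripheral groups, and cell stabilizers may be free products of these. Finite edge stabilizers cannot be achieved for general virtually special peripheral subgroups; see Remark \ref{rem:sharp}.

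Both theorems come from the following statement, which extends the ubiquity theorem of Cooper--Futer to all dimensions, with codimension--one subgroups in place of surface groups. We write $\partial\Gamma$ for the Bowditch boundary of $(\Gamma,\cP)$, which is $S^{n-1}$ for a lattice in $\SO(n,1)$, and $\Lambda K$ for the limit set of a subgroup $K$.

\begin{theorem}\label{thm:ubiquity}
Let $(\Gamma,\cP)$ be as in Theorem \ref{thm:lattice} or Theorem \ref{thm:general}. Let $E\subset\partial\Gamma$ be non-empty, closed and connected, and let $U\subsetneq \partial\Gamma$ be an open set containing $E$. Then there is a convex cocompact subgroup $K\leq\Gamma$ such that $\partial\Gamma\smallsetminus\Lambda K$ is the disjoint union of two $K$--invariant open sets, one containing $E$ and the other containing $\partial\Gamma\smallsetminus U$.
\end{theorem}

For a lattice we may take $E$ and $U$ to be concentric round balls. Then $\Lambda K$ lies in a prescribed thin shell around a round sphere and separates the two sides of that shell.

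Here is the idea. We cut a finite cover along a random set of hypersurfaces, chosen by congruence conditions modulo a large prime. There are enough of them to chop every cusp into compact boxes, so the piece containing the basepoint has no parabolics. There are also so few of them that at most $k$ meet any ball of radius $R$ in the thick part, where $k$ does not depend on $R$. This forces the half-spaces surrounding the piece to fall into small clusters, and the frontier of a cluster is the wall we want.

Congruence selection of hypersurfaces goes back to Millson \cite{Millson}, and finding a closed wall in the boundary of a convex piece is the strategy of \cite{BC}. The estimate on clusters is a deterministic relative of the multi-scale arguments in fractal percolation \cite{CCD}.

We do not show that $K$ can be taken to be a closed manifold group. We also have nothing to say about a non-arithmetic lattice unless it is known to be cubulated, or about uniform lattices. So the question in \cite{BGZ} remains open in those cases. The subgroups we find do have the dimension of a closed hypersurface, as the following application shows.

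\begin{corollary}\label{cor:dimension}
For $n\geq 3$, every non-uniform arithmetic lattice in $\SO(n,1)$, for instance $\SO(n,1;\Z)$, has a convex cocompact subgroup of cohomological dimension $n-1$. This is the largest possible value.
\end{corollary}

\begin{proof}
Take $K$ from Theorem \ref{thm:ubiquity} and pass to a torsion-free subgroup of finite index. Since $\Lambda K\cong\partial K$ separates $S^{n-1}$, Alexander duality gives $\check H^{n-2}(\partial K)\neq 0$. By \cite{BM}, $H^{n-1}(K;\Z K)\neq 0$. Any torsion-free subgroup of the lattice is the fundamental group of a non-compact aspherical $n$--manifold, so it has cohomological dimension at most $n-1$.
\end{proof}

\noindent\textbf{Outline:} Section \ref{sec:walls} fixes notation and reduces the construction of the actions to the construction of walls. Section \ref{sec:sparse} contains the main argument, which perturbs a wall with parabolics to one without. We apply it to cubulated groups in Section \ref{sec:special} and to arithmetic lattices in Section \ref{sec:lattices}.

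\section{Walls and actions on $\CAT$ cube complexes}\label{sec:walls}

Throughout, $\Gamma$ is finitely generated and hyperbolic relative to a finite collection $\cP$ of finitely generated, virtually abelian groups of rank at least two. In particular, each $P\in\cP$ is one-ended.

\subsection{The cusped space}
Fix a finite generating set of $\Gamma$ which contains generators for each $P\in\cP$. We write $B_R(g)$ for the ball of radius $R$ about $g$ in the Cayley graph.

Let $(\cX,d)$ be the cusped space of \cite{GM08}, obtained by attaching a combinatorial horoball to each coset $gP$. It is a locally finite $\delta$--hyperbolic graph with boundary $\partial\Gamma$. Its vertices of depth $0$ are the elements of $\Gamma$, and the word distance between two of them is bounded in terms of $d$. The description of geodesics in horoballs in \cite[\S3]{GM08} gives a constant $c$ with the following properties.
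\begin{enumerate}
\item[(C1)] A vertex of depth $j$ on a geodesic joining two elements of $\Gamma$ lies within $j+c$ of an element of $\Gamma$ on that geodesic.
\item[(C2)] Any vertex of depth $j$ lies within $c$ of a geodesic joining two elements of $\Gamma$, both within $j+c$ of the vertex.
\end{enumerate}

Let $\overline{\cX}$ be the compact space formed by the vertices of $\cX$ together with $\partial\Gamma$. The usual construction of visual metrics \cite[III.H.3]{BH} gives constants $\epsilon>0$ and $\kappa\geq1$, and for each $y\in\Gamma$ a metric $d_y$ on $\overline{\cX}$, such that
\begin{equation}\label{eq:visual}
\kappa^{-1}e^{-\epsilon(a|b)_y}\leq d_y(a,b)\leq \kappa\, e^{-\epsilon(a|b)_y}\qquad\text{for }a\neq b.
\end{equation}
Here $(a|b)_y$ is the Gromov product.

A subset $A\subset\Gamma$ is \emph{relatively quasi-convex} if there is a $\mu$ such that every element of $\Gamma$ on a geodesic of $\cX$ joining two points of $A$ lies within $\mu$ of $A$. For subgroups this agrees with the standard definitions \cite{Hruska}. A subgroup $K$ is convex cocompact exactly when it is a quasi-convex subset of $\cX$. In that case $K$ is finitely generated and $\Lambda K$ contains no parabolic point. A subgroup of $\Gamma$ with no loxodromic element is finite or parabolic \cite[\S2.1]{Reyes}.

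\subsection{Convex cocompact walls}
The \emph{frontier} $\fr A$ of a subset $A\subset\Gamma$ is the set of edges of the Cayley graph with exactly one endpoint in $A$. We write $A^c=\Gamma\smallsetminus A$.

\begin{definition}
A subset $A\subset\Gamma$ is a \emph{convex cocompact wall} if $\fr A\neq\emptyset$ and some convex cocompact subgroup $K$ preserves $A$ and has finitely many orbits on $\fr A$. We let $\Omega_A$ be the set of points of $\partial\Gamma$ which have a neighborhood $V\subset\overline\cX$ with $V\cap\Gamma\subset A$.
\end{definition}

\begin{lemma}\label{lem:sides}
With $A$ and $K$ as above, $\partial\Gamma\smallsetminus\Lambda K$ is the disjoint union of the $K$--invariant open sets $\Omega_A$ and $\Omega_{A^c}$.
\end{lemma}

\begin{proof}
The edges of $\fr A$ accumulate exactly on $\Lambda K$, so neither set meets $\Lambda K$. Let $\xi\in\partial\Gamma\smallsetminus\Lambda K$, and let $V$ be a neighborhood of $\xi$ containing no endpoint of an edge of $\fr A$. It is enough to join any two elements of $\Gamma$ close to $\xi$ by a path of the Cayley graph inside $V$.

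A geodesic of $\cX$ between them stays close to $\xi$. We replace each of its excursions into a horoball by a path in the corresponding coset. Only finitely many horoballs have $d_1$--diameter above a given positive number, and those which are not centered at $\xi$ miss a neighborhood of $\xi$. So any coset we use lies in $V$, unless its horoball is centered at $\xi$. Such a coset has only finitely many elements outside $V$, and it is one-ended, so we can choose the path to avoid them.
\end{proof}

\begin{remark}\label{rem:index}
Let $\Gamma_0\leq\Gamma$ have finite index, with the induced peripheral structure. There is a $\Gamma_0$--equivariant map $\Gamma\to\Gamma_0$ at bounded distance from the identity. It pulls a convex cocompact wall of $\Gamma_0$ back to one of $\Gamma$, with the same subgroup $K$ and the same two open sets. We may therefore pass to finite-index subgroups when we construct walls.
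\end{remark}

The next result is a version of the boundary criteria of Bergeron--Wise \cite{BW} and Einstein--Groves \cite{EG20}. We include the proof in order to keep track of stabilizers.

\begin{proposition}\label{prop:criterion}
Suppose that for all distinct $u,v\in\partial\Gamma$ there is a convex cocompact wall $A$ with $u\in\Omega_A$ and $v\in\Omega_{A^c}$. Then $(\Gamma,\cP)$ acts relatively geometrically on a $\CAT$ cube complex with finite edge stabilizers and convex cocompact hyperplane stabilizers.
\end{proposition}

\begin{proof}
Every bi-infinite geodesic of $\cX$ passes through an element of $\Gamma$. The pairs of endpoints of geodesics through $1$ form a compact set, and the hypothesis is an open condition on $(u,v)$. So there are finitely many convex cocompact walls whose translates separate all pairs of distinct points of $\partial\Gamma$.

Regard these translates as partitions $\{A,A^c\}$ of $\Gamma$. Each edge of the Cayley graph lies in finitely many of their frontiers. The stabilizer of a partition contains the associated group $K$ with finite index, so it is convex cocompact. Let $X$ be the dual cube complex \cite{Sageev,HW14}. Its hyperplane stabilizers are the stabilizers of the partitions.

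\emph{The action is cocompact.} Since the groups $K$ are finitely generated, there is an $r\geq1$ such that the $r$--neighborhood of each frontier is connected in the Cayley graph. Suppose two such neighborhoods are disjoint. Then each lies on one side of the other wall, so one of the four intersections of sides has no frontier and is empty. Hence walls which cross have frontiers within a bounded distance of one another.

The frontiers are uniformly quasi-convex in $\cX$. By the coarse Helly property \cite{CDV}, those of any finite family of pairwise crossing walls all meet a ball $B_{r'}(g)$, where $r'$ does not depend on the family. So these families have bounded size and fall into finitely many orbits. A maximal cube of $X$ is determined by its family, which proves cocompactness.

\emph{Peripheral subgroups fix vertices.} Let $P\in\cP$. By Lemma \ref{lem:sides}, each wall has a side containing all but finitely many elements of $P$. Any two of these sides intersect. The walls with a frontier edge in $P$ fall into finitely many $P$--orbits, and each cuts off a finite subset of $P$. Hence only finitely many of the chosen sides omit $1$. They therefore define a vertex $x_P$ of $X$, which is fixed by $P$.

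\emph{Cell stabilizers.} Let $g$ be loxodromic, and let $A$ be a wall in our collection which separates its fixed points. For each $i$, the wall $g^iA$ separates $g^{-m}$ from $g^m$ when $m$ is large. These walls are distinct, since no non-trivial power of $g$ preserves $\{A,A^c\}$. So $\langle g\rangle$ has unbounded orbits in $X$.

It follows that an infinite cell stabilizer $V$ is parabolic, and after conjugating we may assume $V\leq P$. If the cell had a vertex other than $x_P$, then a finite-index subgroup of $V$ would preserve a wall separating that vertex from $x_P$. This is impossible, because wall stabilizers are convex cocompact. So the cell is the vertex $x_P$, and $V=P$.
\end{proof}

\section{Sparse families of half-spaces}\label{sec:sparse}

We begin by isolating the features that cubulated groups and arithmetic lattices have in common.

Let $\cH$ be a $\Gamma$--set with finitely many orbits and an equivariant involution $h\mapsto h^*$. Suppose that subsets $A_h\subset\Gamma$ are assigned equivariantly to its elements, with $A_{h^*}=A_h^c$. A subset $\cC\subset\cH$ is \emph{symmetric} if it is closed under the involution. A \emph{$\cC$--cell} is a class of elements of $\Gamma$ which lie in the same sets $A_h$ for $h\in\cC$.

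\begin{definition}\label{def:system}
We call $\cH$ an \emph{integral system of half-spaces} if the following hold.
\begin{enumerate}
\item[(H1)] Each edge of the Cayley graph lies in $\fr A_h$ for only finitely many $h$, and the stabilizer of each $h$ is relatively quasi-convex.
\item[(H2)] If $\Gamma'\leq\Gamma$ has finite index and $\cC\subset \cH$ is symmetric and $\Gamma'$--invariant, then the $\Gamma'$--stabilizer of each $\cC$--cell is relatively quasi-convex.
\item[(H3)] There are a homomorphism $\rho\colon\Gamma\to\GL_N(\Z)$ and a $\rho$--equivariant injection $v\colon\cH\to\Z^N$ with $v(h^*)=-v(h)$.
\item[(H4)] Each $P\in\cP$ has a finite-index subgroup $P_0$ and a finite set $\cH_P\subset\cH$ with the following property. For every $a\in P_0$ of infinite order there is an $h\in\cH_P$ such that, for all $p\in P_0$ and $y\in\Gamma$,
\[
a^my\in A_{ph}\quad\text{and}\quad a^{-m}y\notin A_{ph}\qquad\text{for all large }m.
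\]
\end{enumerate}
\end{definition}

Fix such a system for the rest of the section. We discard from $\cH_P$ any element which is not associated to some $a$ in (H4).

\subsection{Choosing a sparse family}
A symmetric set $\cC\subset\cH$ is \emph{$(R,k)$--sparse} if, for every $g\in\Gamma$, at most $k$ pairs $\{h,h^*\}\subset\cC$ have a frontier meeting $B_R(g)$. The point of the next lemma is that $k$ does not depend on $R$.

\begin{lemma}\label{lem:selection}
Let $\cF\subset\cH$ be a finite set whose members have non-empty frontiers, and put $k=4N^2+|\cF|$. For every large enough $R$ there are a finite-index subgroup $\Gamma'\leq\Gamma$ and a symmetric $\Gamma'$--invariant set $\cC\supset\cF$ such that:
\begin{enumerate}
\item $\cC$ is $(R,k)$--sparse;
\item the only members of $\cC$ whose frontiers meet $B_R(1)$ are those of $\cF\cup\cF^*$;
\item $\cC$ meets $gP_0h$ for all $g\in\Gamma$, $P\in\cP$ and $h\in\cH_P$.
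\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cU$ be the set of $h$ whose frontiers meet $B_R(1)$. It is finite by (H1), and we take $R$ large enough that $\cF\subset\cU$. The corresponding set for $B_R(g)$ is $g\,\cU$. Let $x$ be a large parameter and put $J=\lfloor x^{1/3}\rfloor$.

We first choose a prime, by a count like the one used for multiplicative orders in \cite{EM}. For each $P$ and each $h\in\cH_P$, fix an element $a\in P_0$ to which $h$ is associated. By (H4), $a^jh\notin\{h,h^*\}$ for $j\geq1$. So the vectors $v(a^jh)\pm v(h)$ are non-zero. Their entries grow at most exponentially in $j$, so each of them vanishes modulo $O(j)$ primes. Letting $j$ run from $1$ to $J$ excludes $O(x^{2/3})$ primes in all.

There are at least a constant times $x/\log x$ primes in $[x,2x]$. Hence for large $x$ there is a prime $q\in[x,2x]$ such that, writing $\bar v$ for the reduction of $v$ modulo $q$:
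\begin{itemize}
\item $\bar v$ is injective on $\cU$;
\item for each of the pairs $(h,a)$, the vectors $\bar v(h),\bar v(ah),\dots,\bar v(a^Jh)$ are distinct up to sign.
\end{itemize}
Both properties persist after translating by any $g\in\Gamma$. The image under $\bar v$ of a translated set depends only on $\rho(g)$ modulo $q$, for which there are at most $q^{N^2}$ possibilities.

Now form a random subset $\Sigma\subset(\Z/q)^N$ by including each pair $\{\pm w\}$ independently with probability $x^{-1/4}$. We bound the probabilities of three bad events.

The probability that some set $\bar v(g\,\cU)$ contains $4N^2+1$ pairs from $\Sigma$ is at most
\[
(2x)^{N^2}\bigl(|\cU|\,x^{-1/4}\bigr)^{4N^2+1}=O(x^{-1/4}).
\]
The probability that $\Sigma$ meets $\bar v(\cU)$ is at most $|\cU|x^{-1/4}$. The probability that $\Sigma$ misses some set $\bar v(\{gh,gah,\dots,ga^Jh\})$ is at most
\[
\Bigl(\sum_{P}|\cH_P|\Bigr)(2x)^{N^2}\bigl(1-x^{-1/4}\bigr)^{J+1}=O\bigl(x^{N^2}e^{-x^{1/12}}\bigr).
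\]
All three bounds tend to $0$ as $x\to\infty$, so for large $x$ some $\Sigma$ avoids all three events.

Let $\cC$ be the preimage under $\bar v$ of $\Sigma\cup\pm\bar v(\cF)$, and let $\Gamma'$ be the kernel of $\rho$ modulo $q$. Since $\bar v$ is injective on each $g\,\cU$, adding $\pm\bar v(\cF)$ to $\Sigma$ adds at most $|\cF|$ pairs to $\cC\cap g\,\cU$. This gives (1), and the other two events give (2) and (3).
\end{proof}

\subsection{Chains of half-spaces}
For $h\in\cH$ with $A_h\neq\emptyset$, let $N_h$ consist of $A_h$ and its neighbors in the Cayley graph, and let $Z_h$ be the closure of $N_h$ in $\overline\cX$.

By (H1), the stabilizer of $h$ has finitely many orbits on $\fr A_h$, so the frontier is relatively quasi-convex. A subset of $\Gamma$ with relatively quasi-convex frontier is itself relatively quasi-convex \cite[\S7]{HW14}. Since $\cH$ has finitely many orbits, there is a single constant $\mu$ such that every element of $\Gamma$ on a geodesic joining two points of $N_h$ lies within $\mu$ of $A_h$.

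For $y\in\Gamma\smallsetminus A_h$, define
\[
t_y(h)=\min_{a,b\in N_h}(a|b)_y,\qquad r_y(h)=e^{-\epsilon t_y(h)}.
\]
By \eqref{eq:visual}, the $d_y$--diameter of $Z_h$ is at most $\kappa\, r_y(h)$.

Choose $a,b\in N_h$ realizing the minimum. The \emph{top} of $h$, as seen from $y$, is the vertex at distance $\lfloor t_y(h)\rfloor$ from $y$ on a geodesic $[y,a]$. By hyperbolicity, and after enlarging $c$, the top lies within $c$ of $[a,b]$, and within $c$ of $[y,a']$ for every $a'\in N_h$.

\begin{lemma}\label{lem:top}
There are a constant $c_0$ and an increasing function $f$ with the following properties. Suppose $y\notin A_h\neq\emptyset$, and let $m$ be the top of $h$ as seen from $y$. Let $j$ be the depth of $m$.
\begin{enumerate}
\item Some edge of $\fr A_h$ lies within $f(j)$ of $m$.
\item If $j>c_0$, then $Z_h$ contains the parabolic point of the horoball containing $m$.
\end{enumerate}
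In particular, an upper bound on $t_y(h)$ gives an upper bound on the word distance from $y$ to $\fr A_h$.
\end{lemma}

\begin{proof}
(1) By (C1) and relative quasi-convexity, some element of $A_h$ lies within a distance of $m$ bounded in terms of $j$. We claim the same is true of $A_h^c$.

If $t_y(h)\leq c+1$, we can use $y$. Otherwise, let $m'$ be a vertex on $[y,m]$ with
\[
t_y(h)-c-2\leq d(y,m')<t_y(h)-c.
\]
By (C2), $m'$ lies within $c$ of a geodesic joining two elements $a',b'\in\Gamma$, whose distances from $m$ are bounded in terms of $j$. Then $(a'|b')_y\leq d(y,m')+c<t_y(h)$. So one of $a',b'$ is not in $A_h$, which proves the claim.

A shortest path in the Cayley graph between the two elements we have found has length bounded in terms of $j$, and it contains an edge of $\fr A_h$.

(2) Let $gP$ be the coset under $m$. Let $T$ be a word neighborhood of $gP$, of a fixed radius large enough that $T$ contains every element of $\Gamma$ within $\mu$ of $gP$. The geodesic $[a,b]$ reaches depth greater than $c_0-c$ in the horoball. Its points of entry and exit are at distance at least $2(c_0-c)$ from each other, and each is within $\mu$ of $A_h$. So $A_h\cap T$ has diameter at least $2(c_0-c-\mu)$.

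We claim that $A_h\cap T$ is infinite if $c_0$ is large. This is clear if $T\subset A_h$. Otherwise $\fr A_h$ has an edge in $T$, because $T$ is connected. By (H1), there are finitely many $\Gamma$--orbits of pairs $(h,gP)$ for which this happens. So there is a uniform bound on the diameters of those sets $A_h\cap T$ which are finite, and the claim follows. An infinite subset of $T$ accumulates at the parabolic point.

The last assertion follows from (1), since $j\leq d(y,m)\leq t_y(h)$.
\end{proof}

A \emph{chain} is a sequence $h_1,\dots,h_s$ such that $Z_{h_i}\cap Z_{h_{i+1}}\neq\emptyset$ for each $i$. The next lemma says that in a sparse family, a chain of any length is not much bigger than its biggest member.

\begin{lemma}\label{lem:chain}
Let $k\geq2$ and put $C=(k+1)(\kappa+1)$. There is an $R_0=R_0(k)$ with the following property. Let $\cC$ be $(R,k)$--sparse for some $R\geq R_0$, let $y\in\Gamma$, and let $h_1,\dots,h_s\in\cC$ be a chain with $y\notin A_{h_i}\neq\emptyset$ for all $i$. Then
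\[
\diam_{d_y}\bigl(Z_{h_1}\cup\dots\cup Z_{h_s}\bigr)\leq C\max_i r_y(h_i).
\]
\end{lemma}

\begin{proof}
We use induction on $s$, the case $s=1$ being clear. Put $r=\max_i r_y(h_i)$.

Given two points of the union, take a shortest chain made from the $h_i$ which joins them. If it has fewer than $s$ members, the inductive hypothesis applies. We may therefore assume that non-consecutive members of our chain have disjoint sets $Z_{h_i}$. In particular, the $h_i$ are distinct and no point lies in three of the $Z_{h_i}$.

Call $h_i$ \emph{big} if $r_y(h_i)>r/C$, and \emph{small} otherwise. At least one member is big. So by induction, the union over any run of consecutive small members has diameter at most $C\cdot r/C=r$. If there are at most $k$ big members, then the whole union has diameter at most $k\kappa r+(k+1)r\leq Cr$, as required.

Suppose instead that there are more than $k$ big members, and consider the first $k+1$ of them. Together with the runs between them, they cover a set of diameter at most $(k+1)\kappa r+kr\leq Cr$. Write $r=e^{-\epsilon t}$. For these $k+1$ members,
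\[
t\leq t_y(h_i)\leq t+\epsilon^{-1}\log C.
\]
By \eqref{eq:visual}, any two distinct points in their sets $N_{h_i}$ have Gromov product at least $t-\epsilon^{-1}\log(\kappa C)$ at $y$. So the geodesics from $y$ to these points fellow-travel almost as far as the tops. Hence the $k+1$ tops lie in a ball $B\subset\cX$ whose radius $L$ depends only on $k$.

If the center of $B$ has depth greater than $L+c_0$, then all the tops lie in one horoball, at depth greater than $c_0$. By Lemma \ref{lem:top}(2), the $k+1\geq 3$ sets $Z_{h_i}$ have a point in common, which is a contradiction.

Otherwise the tops have depth at most $2L+c_0$. By Lemma \ref{lem:top}(1), the $k+1$ frontiers all come within $L+f(2L+c_0)$ of the center of $B$. So they all meet a ball $B_{R_0}(g)$, where $R_0$ depends only on $k$. None of the sets $A_{h_i}$ contains $y$, so these frontiers come from $k+1$ distinct pairs $\{h_i,h_i^*\}$. This contradicts sparseness.
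\end{proof}

\subsection{Removing the parabolics from a wall}

\begin{proposition}\label{prop:perturb}
Let $\cF\subset\cH$ be finite and non-empty, with $1\notin A_h\neq\emptyset$ for all $h\in\cF$. Suppose that any two members of $\cF$ are joined by a chain in $\cF$. For every $\eta>0$ there is a convex cocompact wall $A$ which contains $\bigcup_{h\in\cF}A_h$ and lies in the closed $\eta$--neighborhood of $\bigcup_{h\in\cF}Z_h$ for the metric $d_1$.
\end{proposition}

\begin{proof}
Put $k=4N^2+|\cF|$, and let $C$ and $R_0$ be given by Lemma \ref{lem:chain}. By Lemma \ref{lem:top}, we can choose $R\geq R_0$ so large that $r_1(h)\leq\eta/C$ whenever $1\notin A_h\neq\emptyset$ and $\fr A_h$ misses $B_R(1)$. Increasing $R$ if necessary, take $\Gamma'$ and $\cC$ from Lemma \ref{lem:selection}.

Let $Y$ be the $\cC$--cell containing $1$, and let $H$ be its stabilizer in $\Gamma'$. An element of $\Gamma'$ which takes one point of $Y$ into $Y$ preserves $Y$. So $H$ has finitely many orbits on $Y$.

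\emph{Step 1: $H$ is convex cocompact.} It is relatively quasi-convex by (H2). Suppose that $H\cap gPg^{-1}$ is infinite. Then it contains an element $gag^{-1}$ with $a\in P_0$ of infinite order. Let $h\in\cH_P$ be associated to $a$. By Lemma \ref{lem:selection}(3), $gph\in\cC$ for some $p\in P_0$. Apply (H4) with $y=g^{-1}$. For large $m$, the set $A_{gph}$ contains $ga^mg^{-1}$ but not $ga^{-m}g^{-1}$. This is absurd, since both elements lie in $Y$.

\emph{Step 2: the wall.} Let $\cC_Y$ be the set of $h\in\cC$ with $1\notin A_h\neq\emptyset$. The sets $A_h$ with $h\in\cC_Y$ are disjoint from $Y$, and they cover $\Gamma\smallsetminus Y$. Being joined by a chain in $\cC_Y$ is an equivalence relation on $\cC_Y$, and we call its classes \emph{clusters}. They are permuted by $H$, and members of different clusters have disjoint sets $N_h$.

Let $\cK$ be the cluster containing $\cF$. Let $K$ be its stabilizer in $H$, and put
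\[
A=\bigcup_{h\in\cK}A_h .
\]
Then $K$ preserves $A$, and $\fr A\neq\emptyset$ because $1\notin A\neq\emptyset$.

A neighbor of $A$ lies in $N_h$ for some $h\in\cK$, so it cannot belong to a half-space of another cluster. Hence every edge of $\fr A$ joins $A$ to $Y$. The group $H$ has finitely many orbits of edges leaving $Y$, and each such edge determines a cluster. So $K$ has finitely many orbits on $\fr A$.

\emph{Step 3: $A$ is close to $\cF$.} By Lemma \ref{lem:selection}(2) and the choice of $R$, every $h\in\cK\smallsetminus\cF$ has $r_1(h)\leq\eta/C$. Such an $h$ is the last member of a chain in $\cK\smallsetminus\cF$ whose first member meets $Z_{h'}$ for some $h'\in\cF$. By Lemma \ref{lem:chain}, this chain has diameter at most $\eta$. So $A$ lies in the required neighborhood.

\emph{Step 4: $K$ is convex cocompact.} Let $F\subset Y$ be the set of endpoints in $Y$ of edges of $\fr A$. By Step 2, it is enough to show that $F$ is quasi-convex in $\cX$.

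Let $a,b\in F$ be distinct, and let $z$ be a point on a geodesic $[a,b]$. By Step 1, $Y$ is quasi-convex in $\cX$, say with constant $\nu$. So some $y\in Y$ lies within $\nu$ of $z$. Then $(a|b)_y\leq\nu$, and hence $d_y(a,b)\geq\kappa^{-1}e^{-\epsilon\nu}$.

The points $a$ and $b$ lie in sets $N_h$ with $h\in\cK$, so they are joined by a chain in $\cK$. Apply Lemma \ref{lem:chain} with basepoint $y$. Some member $h$ of the chain satisfies
\[
r_y(h)\geq (C\kappa)^{-1}e^{-\epsilon\nu}.
\]
By Lemma \ref{lem:top}, the word distance from $y$ to $A_h\subset A$ is then bounded independently of $a$, $b$ and $z$. Since $y\notin A$, the same bound holds for the distance from $y$ to $F$.
\end{proof}

We will apply the proposition in the following form. Say that $\cF$ \emph{surrounds $E$ inside $U$} if $\cF\subset\cH$ is finite and:
\begin{itemize}
\item for each $h\in\cF$ we have $1\notin A_h$, $Z_h\cap E\neq\emptyset$ and $Z_h\cap\partial\Gamma\subset U$;
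\item $\bigcup_{h\in\cF}A_h$ contains all elements of $\Gamma$ in some neighborhood of $E$.
\end{itemize}

\begin{corollary}\label{cor:surround}
Let $E\subset\partial\Gamma$ be non-empty, closed and connected, and let $U\subset\partial\Gamma$ be open. If some $\cF$ surrounds $E$ inside $U$, then there is a convex cocompact wall $A$ with $E\subset\Omega_A$ and $\partial\Gamma\smallsetminus U\subset\Omega_{A^c}$.
\end{corollary}

\begin{proof}
The closed sets $Z_h$ with $h\in\cF$ cover the connected set $E$, and each of them meets it. So any two members of $\cF$ are joined by a chain in $\cF$. Their union is compact and disjoint from $\partial\Gamma\smallsetminus U$. Apply Proposition \ref{prop:perturb} with $\eta$ smaller than the distance between these two sets.
\end{proof}

\section{Relatively geometric actions: cubulated groups}\label{sec:special}

In this section we prove Theorem \ref{thm:general}, along with the corresponding case of Theorem \ref{thm:ubiquity}.

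Reyes \cite[Corollary 1.3]{Reyes} proved that a cubulated group which is hyperbolic relative to virtually abelian subgroups is virtually compact special. By Haglund--Wise \cite{HW08} and Davis--Januszkiewicz \cite{DJ}, it then has a finite-index subgroup which embeds in a finitely generated right-angled Coxeter group $W$, and which acts freely and cocompactly on a convex subcomplex $D$ of the Davis complex of $W$. By Remark \ref{rem:index}, while constructing walls we may assume that this subgroup is $\Gamma$ itself.

Fix a vertex $x_0\in D$. Let $\cH$ be the set of half-spaces of $D$, and put $A_h=\{g\in\Gamma: gx_0\in h\}$.

\begin{lemma}\label{lem:special}
$\cH$ is an integral system of half-spaces.
\end{lemma}

\begin{proof}
Two vertices of $D$ are separated by finitely many hyperplanes. The stabilizer of a half-space acts cocompactly on the carrier of its hyperplane, which is convex. In the setting of (H2), the stabilizer of a $\cC$--cell acts cocompactly on an intersection of half-spaces, which is also convex. So both kinds of stabilizer are undistorted, and hence relatively quasi-convex \cite[Theorem 1.5]{Hruska}. This proves (H1) and (H2).

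Since $W$ is right-angled, its Tits representation preserves the lattice spanned by the simple roots. The half-spaces of the Davis complex correspond equivariantly and bijectively to the roots, with opposite half-spaces going to opposite roots. Distinct half-spaces of $D$ come from distinct half-spaces of the Davis complex. This proves (H3).

For (H4), let $P_0\leq P$ be free abelian of finite index. By the Flat Torus Theorem \cite[II.7.1]{BH}, $P_0$ acts cocompactly by translations on a flat in $D$. The hyperplanes meeting this flat fall into finitely many $P_0$--orbits. Let $\cH_P$ consist of both half-spaces of a representative of each orbit.

A non-trivial $a\in P_0$ has an axis in the flat, and this axis crosses some hyperplane transversally. After translating the axis by $P_0$, we may assume that its positive end lies in some $h\in\cH_P$ and its negative end lies in $h^*$. For $p\in P_0$, the image of the axis under $p$ is another axis of $a$, and it crosses the hyperplane of $ph$ in the same direction. The distance to that hyperplane is a convex function on the axis which vanishes at a single point. So it tends to infinity in both directions. Every $\langle a\rangle$--orbit stays a bounded distance from the axis, and (H4) follows.
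\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:general} and \ref{thm:ubiquity} for cubulated groups]
Let $E$ and $U$ be as in Theorem \ref{thm:ubiquity}. Let $D_0\subset D$ be the convex hull of a large ball about $x_0$. It is a finite subcomplex. Let $\cF_0$ be the finite set of half-spaces which are disjoint from $D_0$ and whose hyperplanes are dual to edges leaving $D_0$.

Every vertex outside $D_0$ lies in a member of $\cF_0$. So the sets $A_h$ with $h\in\cF_0$ cover all but finitely many elements of $\Gamma$, and none of them contains $1$. Their frontiers are far from $1$. By Lemma \ref{lem:top}, if the ball is large enough then each non-empty $Z_h$ with $h\in \cF_0$ has $d_1$--diameter less than the distance from $E$ to $\partial\Gamma\smallsetminus U$.

Let $\cF$ be the set of $h\in\cF_0$ such that $Z_h$ meets $E$. The remaining sets $Z_h$ are closed and disjoint from $E$, so $\cF$ surrounds $E$ inside $U$. Corollary \ref{cor:surround} gives a convex cocompact wall $A$ with $E\subset\Omega_A$ and $\partial\Gamma\smallsetminus U\subset\Omega_{A^c}$. By Remark \ref{rem:index} and Lemma \ref{lem:sides}, this proves Theorem \ref{thm:ubiquity} for the original group.

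Taking $E=\{u\}$ and $U=\partial\Gamma\smallsetminus\{v\}$ verifies the hypothesis of Proposition \ref{prop:criterion}, and Theorem \ref{thm:general} follows.
\end{proof}

\section{Relatively geometric actions: lattices in $\SO(n,1)$}\label{sec:lattices}

Let $\Gamma\leq\SO(n,1)$ be a non-uniform arithmetic lattice with $n\geq3$. Its cusp subgroups are virtually $\Z^{n-1}$, so the standing assumptions of Section \ref{sec:walls} hold. We identify $\partial\Gamma$ with the sphere at infinity of $\Hy^n$.

Up to conjugacy, $\Gamma$ is commensurable with $\SO(Q,\Z)$ for an integral quadratic form $Q$ of signature $(n,1)$ \cite[\S6.4]{Morris}. By Remark \ref{rem:index}, while constructing walls we may assume that $\Gamma\leq\SO(Q,\Z)$ and that $\Gamma$ preserves each sheet of the hyperboloid $Q=-1$. We take one sheet as our model of $\Hy^n$.

A vector $w\in\Z^{n+1}$ with $Q(w)>0$ defines a \emph{rational hyperplane} $w^\perp\subset\Hy^n$ and a half-space $\{z:\langle z,w\rangle>0\}$, which meets the sphere at infinity in a round ball. Such balls are dense among all round balls. Fix a point $o\in\Hy^n$ which lies on no rational hyperplane, and put
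\[
A_w=\{g\in\Gamma:\langle go,w\rangle>0\},\qquad w^*=-w.
\]

Each $P\in\cP$ fixes a rational isotropic line $\ell$. Choose integral vectors $w_1,\dots,w_{n-1}\in\ell^\perp$ which project to a basis of $\ell^\perp/\ell$. They satisfy $Q(w_i)>0$. Put $\cH_P=\{\pm w_1,\dots,\pm w_{n-1}\}$.

\begin{lemma}\label{lem:arithmetic}
Let $\cH$ be a finite union of $\Gamma$--orbits of integral vectors with $Q>0$. Suppose that $\cH$ is closed under negation and contains each $\cH_P$. Then $\cH$ is an integral system of half-spaces.
\end{lemma}

\begin{proof}
Condition (H3) holds with $v(w)=w$.

The form $Q$ takes finitely many values on $\cH$. So only finitely many $w\in\cH$ have hyperplanes meeting a given compact subset of $\Hy^n$. This gives the first part of (H1).

Let $\Hy^n_0$ be the complement of an invariant family of small disjoint open horoballs at the cusps. The group $\Gamma$ acts cocompactly on $\Hy^n_0$. By local finiteness, the stabilizer of $w$ acts cocompactly on $w^\perp\cap\Hy^n_0$. In the setting of (H2), a $\cC$--cell consists of those $g$ for which $go$ lies in a given component of the complement of the hyperplanes of $\cC$. Its $\Gamma'$--stabilizer acts cocompactly on the intersection of $\Hy^n_0$ with the closure of that component. Hyperplanes and components are convex, so in both cases the stabilizer is relatively quasi-convex \cite[\S6]{Hruska}. This proves (H1) and (H2).

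For (H4), use the upper half-space model with $\ell$ at infinity. Let $P_0\leq P$ be the finite-index subgroup of translations. The hyperplanes $w_i^\perp$ are vertical, and their Euclidean normals are linearly independent. So a non-trivial translation is transverse to one of them, and therefore to all of its $P_0$--translates. Choosing the sign of $w_i$ appropriately gives (H4).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:lattice} and \ref{thm:ubiquity} for arithmetic lattices]
Let $E$ and $U$ be as in Theorem \ref{thm:ubiquity}. Cover $E$ by finitely many open round balls which are bounded by rational hyperplanes. We may assume that each ball meets $E$, has closure in $U$, and is small enough that its half-space does not contain $o$.

Let $\cF$ be a set of integral vectors defining these half-spaces. Let $\cH$ be the union of the $\Gamma$--orbits of $\pm\cF$ and of the sets $\cH_P$. By Lemma \ref{lem:arithmetic}, $\cH$ is an integral system of half-spaces.

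For $w\in\cF$, the set $Z_w\cap\partial\Gamma$ is the corresponding closed ball. Every point of the open ball has a neighborhood whose intersection with $\Gamma$ lies in $A_w$. So $\cF$ surrounds $E$ inside $U$. Now Corollary \ref{cor:surround}, Remark \ref{rem:index} and Lemma \ref{lem:sides} prove Theorem \ref{thm:ubiquity}.

As before, taking $E$ to be a point and $U$ to be the complement of another point allows us to apply Proposition \ref{prop:criterion}. This proves Theorem \ref{thm:lattice}.
\end{proof}

\begin{remark}\label{rem:sharp}
In Theorem \ref{thm:general}, the hypothesis that the peripheral subgroups are virtually abelian cannot be weakened to virtual specialness.

Suppose that $(\Gamma,\cP)$ has residually finite peripheral subgroups and acts relatively geometrically with finite edge stabilizers. Each infinite $P\in\cP$ then fixes a unique vertex, and the infinite cell stabilizers are exactly the conjugates of these groups. So we may take $\mathcal Q=\cP$ in the Dehn filling theorem of Einstein--Groves \cite[Corollary 4.2]{EG22}. Every filling is a $\cP$--filling, so that theorem says that \emph{all} sufficiently long peripherally finite fillings of $\Gamma$ are virtually special.

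On the other hand, Lubotzky--Manning--Wilton \cite{LMW} give a virtually special hyperbolic group, with a malnormal collection of quasi-convex subgroups, which has arbitrarily long fillings that are infinite and have Property (T). That pair has no relatively geometric action with finite edge stabilizers. In our argument, the abelian hypothesis enters through (H4), which lets a sparse family of half-spaces cut every parabolic element.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem{BC} M. Baker and D. Cooper, \emph{Finite-volume hyperbolic 3-manifolds contain immersed quasi-Fuchsian surfaces}, Algebr. Geom. Topol. 15 (2015).

\bibitem{BHW} N. Bergeron, F. Haglund and D. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011).

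\bibitem{BW} N. Bergeron and D. Wise, \emph{A boundary criterion for cubulation}, Amer. J. Math. 134 (2012).

\bibitem{BM} M. Bestvina and G. Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991).

\bibitem{BGZ} C. Bregman, D. Groves and K. Zhu, \emph{Relatively geometric actions of K\"ahler groups on $\CAT$ cube complexes}, arXiv:2210.12850.

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CCD} J. T. Chayes, L. Chayes and R. Durrett, \emph{Connectivity properties of Mandelbrot's percolation process}, Probab. Theory Related Fields 77 (1988).

\bibitem{CDV} V. Chepoi, F. Dragan and Y. Vax\`es, \emph{Core congestion is inherent in hyperbolic networks}, Proc. ACM--SIAM Symposium on Discrete Algorithms, 2017.

\bibitem{CF} D. Cooper and D. Futer, \emph{Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds}, Geom. Topol. 23 (2019).

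\bibitem{DJ} M. Davis and T. Januszkiewicz, \emph{Right-angled Artin groups are commensurable with right-angled Coxeter groups}, J. Pure Appl. Algebra 153 (2000).

\bibitem{EG20} E. Einstein and D. Groves, \emph{Relative cubulations and groups with a 2-sphere boundary}, Compos. Math. 156 (2020).

\bibitem{EG22} E. Einstein and D. Groves, \emph{Relatively geometric actions on $\CAT$ cube complexes}, J. Lond. Math. Soc. 105 (2022).

\bibitem{EM} P. Erd\H{o}s and M. R. Murty, \emph{On the order of $a$ (mod $p$)}, CRM Proc. Lecture Notes 19, 1999.

\bibitem{GM08} D. Groves and J. F. Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. 168 (2008).

\bibitem{GM22} D. Groves and J. F. Manning, \emph{Specializing cubulated relatively hyperbolic groups}, J. Topol. 15 (2022).

\bibitem{HW08} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

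\bibitem{Hruska} G. C. Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010).

\bibitem{HW14} G. C. Hruska and D. Wise, \emph{Finiteness properties of cubulated groups}, Compos. Math. 150 (2014).

\bibitem{KM} J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012).

\bibitem{KW} J. Kahn and A. Wright, \emph{Nearly Fuchsian surface subgroups of finite covolume Kleinian groups}, Duke Math. J. 170 (2021).

\bibitem{LMW} A. Lubotzky, J. F. Manning and H. Wilton, \emph{Generalized triangle groups, expanders, and a question of Agol and Wise}, Comment. Math. Helv. 94 (2019).

\bibitem{MZ} J. Masters and X. Zhang, \emph{Closed quasi-Fuchsian surfaces in hyperbolic knot complements}, Geom. Topol. 12 (2008).

\bibitem{Millson} J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976).

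\bibitem{Morris} D. Witte Morris, \emph{Introduction to arithmetic groups}, Deductive Press, 2015.

\bibitem{Reyes} E. Reyes, \emph{On cubulated relatively hyperbolic groups}, Geom. Topol. 27 (2023).

\bibitem{Sageev} M. Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. 71 (1995).

\end{thebibliography}

\end{document}
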